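\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bM}{\mathbf M}
\newcommand{\bI}{\mathbf I}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bE}{\mathbf E}
\newcommand{\bN}{\mathbf N}
\newcommand{\bk}{\mathbf k}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ms}{M^\sharp}
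\newcommand{\step}[1]{\medskip\emph{STEP #1:}}

\begin{document}

\title{The sharp lifespan for 1D cubic focusing Schr\"odinger flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider one dimensional Schr\"odinger flows with a bounded, conservative cubic nonlinearity, and non-localized initial data of size $\epsilon$ in $L^2$. Ifrim and Tataru proved that the solutions keep this size on the $\epsilon^{-8}$ time-scale, and conjectured that this is sharp for generic focusing flows. We disprove their conjecture and find the correct time-scale, which is $\epsilon^{-12}$.

Under the same assumptions, we prove that all solutions keep their size up to times of order $\epsilon^{-12}$. On this time-scale, generic focusing flows have solutions which grow by any prescribed factor, and an explicit flow in the class has solutions which blow up. A variant of this example shows that $\epsilon^{-8}$ cannot be exceeded if the nonlinearity is conservative only in a weaker sense.
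\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

How long does a small solution to a one dimensional cubic dispersive equation stay small? For \emph{localized} data there is by now a large body of global results, see for instance \cite{HN,IT-NLS}. For data which is merely \emph{small}, the nonlinearity is not perturbative on long time-scales, and its sign matters. In the defocusing case Ifrim and Tataru \cite{IT1} obtained global dispersive solutions without using any exact conservation law. This was later extended to quasilinear flows \cite{IT3}, to other dispersion relations \cite{IT4} and, with Martinez, to negative Sobolev spaces \cite{IMT}.

In the focusing case small solitons rule out global dispersion. Here Ifrim and Tataru \cite{IT2} proved that data of size $\epsilon$ yields solutions of comparable size on the $\epsilon^{-8}$ time-scale. The same time-scale appears in their quasilinear result \cite{IT3} and in their general conjecture \cite{IT-survey}, and to our knowledge it has not been improved. Its optimality is Conjecture~3 in \cite{IT2}:

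\begin{conjecture}[\cite{IT2}]
The $\epsilon^{-8}$ lifespan bound is sharp for generic focusing flows in the class described below.
\end{conjecture}

We show that this bound is not sharp for any flow in the class, and that the conjecture becomes true once $\epsilon^{-8}$ is replaced by $\epsilon^{-12}$.

\subsection{Cubic NLS problems in one space dimension}
As in \cite{IT2}, we study the problem
\begin{equation}\label{nls}
iu_t+u_{xx}=C(u,\bar u,u),\qquad u(0)=u_0,
\end{equation}
for $u:\R\times\R\to\mathbb C$. The translation invariant trilinear form $C$ has a symbol $c(\xi_1,\xi_2,\xi_3)$ which is symmetric in $\xi_1,\xi_3$. Keeping the labels of \cite{IT2}, we assume that it is
\begin{enumerate}
\item[(H1)] Bounded and regular: $|\partial^\alpha c|\le c_\alpha$ in $\R^3$ for every multi-index $\alpha$.
\item[(H2)] Conservative: $\Im c(\xi,\xi,\eta)=0$ for all $\xi,\eta\in\R$.
\end{enumerate}
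The following condition plays a role only in the optimality results:
\begin{enumerate}
\item[(H4)] Focusing: $\sup_\xi c(\xi,\xi,\xi)<0$.
\end{enumerate}
The result we improve is as follows.

\begin{theorem}[\cite{IT2}]\label{t:IT}
Assume (H1), (H2) and $\|u_0\|_{L^2}\le\epsilon\ll1$. Then the solution to \eqref{nls} exists and satisfies $\|u(t)\|_{L^2}\lesssim\epsilon$ for $0\le t\ll\epsilon^{-8}$. On each subinterval $I$ with $|I|\le\epsilon^{-6}$ we have
\begin{equation}\label{IT-bounds}
\|u\|_{L^6(I\times\R)}\lesssim\epsilon^{\frac23},\qquad
\sup_{x_0}\|\partial_x(u\bar u(\cdot+x_0))\|_{L^2(I;H^{-\frac12})}\lesssim\epsilon^2 .
\end{equation}
\end{theorem}

\subsection{The main results}
Below $u_k$ denotes the part of $u$ at distance less than one from the frequency $k\in\Z$, see \eqref{def-f}.

\begin{theorem}\label{t:main}
Assume (H1) and (H2). There is $\kappa>0$ so that, if $\|u_0\|_{L^2}\le\epsilon\ll1$, then the solution to \eqref{nls} exists on $I_\epsilon=[-\kappa\epsilon^{-12},\kappa\epsilon^{-12}]$ and has the following properties:
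\begin{enumerate}[label=(\roman*)]
\item Uniform $L^2$ bound: for $t\in I_\epsilon$ we have $\|u(t)\|_{L^2}\le2\epsilon$, and
\begin{equation}\label{main-mass}
\big|\|u(t)\|_{L^2}^2-\|u_0\|_{L^2}^2\big|\lesssim\epsilon^4+\epsilon^{14}|t|.
\end{equation}
\item Transversal bilinear bound: for every interval $I\subset I_\epsilon$,
\begin{equation}\label{main-bi}
\sum_{|k-l|\ge4}|k-l|\,\|u_ku_l\|_{L^2(I\times\R)}^2\lesssim\epsilon^4+\epsilon^{12}|I|.
\end{equation}
\item Strichartz and bilinear bounds: \eqref{IT-bounds} holds for all $I\subset I_\epsilon$ with $|I|\le\epsilon^{-6}$.
\end{enumerate}
\end{theorem}

The exponent $12$ is optimal even as far as existence is concerned. Let $\vartheta(p)=p^2/(1+p^2)$ and
\begin{equation}\label{def-g}
g_4=\vartheta(\xi_1-\xi_2)\,\vartheta(\xi_3-\xi_2),\qquad
g_2=\tfrac12\big(\vartheta(\xi_1-\xi_2)+\vartheta(\xi_3-\xi_2)\big).
\end{equation}

\begin{theorem}\label{t:blowup}
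Let $c=-2+i\delta g_n$, where $n\in\{2,4\}$ and $\delta>0$ is small enough. For $0<\epsilon\le1$ consider the data
\[
u_0(x)=\lambda_0\sech(\lambda_0x),\qquad\lambda_0=\epsilon^2/2,
\]
whose $L^2$ norm is $\epsilon$. Then the solution to \eqref{nls} has a finite forward lifespan
\[
T_*\approx\delta^{-1}\epsilon^{-4-2n},
\]
and $\|u(t)\|_{L^2}\to\infty$ as $t\nearrow T_*$.
\end{theorem}

For $n=4$ the symbol satisfies (H1), (H2), (H4), and $T_*\approx\delta^{-1}\epsilon^{-12}$. For $n=2$ it does not satisfy (H2), but $c$ and $\nabla c$ are real at the points $(\xi,\xi,\xi)$. This is the weaker conservative condition under which the $\epsilon^{-8}$ lifespan is conjectured in \cite{IT-survey}. Hence in that generality the exponent $8$ cannot be raised.

Our last result is the corrected form of the conjecture. Let $\cF$ be the set of symbols satisfying (H1), (H2), (H4), with the topology of uniform convergence of each derivative. It is an open subset of a real Fr\'echet space.

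\begin{theorem}\label{t:generic}
For each $A>1$ there is an open dense set $\cF_A\subset\cF$ with the following property. If $c\in\cF_A$, then for all sufficiently small $\epsilon$ there are a Schwartz solution $u$ to \eqref{nls} and a time $t$ so that
\[
\|u(0)\|_{L^2}=\epsilon,\qquad\|u(t)\|_{L^2}\ge A\epsilon,\qquad|t|\lesssim_{c,A}\epsilon^{-12}.
\]
\end{theorem}

Thus for a residual set of focusing symbols this holds for every $A$. The sign of $t$ may depend on $c$ and $A$, and we do not claim that generic flows blow up.

The proofs rely on three ideas.

\medskip
\emph{1. A cancellation in the six-linear error.} We start from the corrected mass of \cite{IT1}, a construction which goes back to the I-method \cite{I-method}. Its time derivative is six-linear, and is estimated in \cite{IT2} like $\int|u|^6dx$. For a soliton of mass $\lambda\approx\epsilon^2$ this has size $\lambda^5$, which leads to $\epsilon^{-8}$. However, the symmetrized symbol vanishes to second order when all frequencies are equal. For the soliton this gives $\lambda^7$, and hence $\epsilon^{-12}$.

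\medskip
\emph{2. Interaction Morawetz bounds at all scales.} To use this cancellation we must show that a general solution does not concentrate too often on frequency scales between $\epsilon^2$ and $1$. We do this with a weighted sum of interaction functionals, one for each dyadic scale. Such functionals originate in \cite{CKSTT,PV,IT1}. Ours only pair the masses of waves with different velocities, like Glimm's interaction potential \cite{Glimm}. The way smaller scales feed into larger ones is reminiscent of Dodson's long time Strichartz estimates \cite{Dodson}. All our estimates are carried out at fixed time.

\medskip
\emph{3. Slowly modulated solitons.} The growing solutions are solitons whose parameters drift as predicted by formal perturbation theory \cite{KN}. To justify this we use modulation \cite{Weinstein} and the conjugation of the linearized cubic NLS to the free flow, due to Chang, Gustafson, Nakanishi and Tsai \cite{CGNT}. Combining this conjugation with virial estimates is an idea of Martel \cite{Martel}, see also \cite{Rialland}, and the coercivity of the virial on odd functions comes from \cite{KMM}. For generic flows the soliton also accelerates, and we turn this into a source of local decay.

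\subsection{An outline of the paper}
Section~\ref{s:df} contains the density-flux identities and Section~\ref{s:Mor} the interaction Morawetz bounds. They are combined in Section~\ref{s:energy} to prove Theorem~\ref{t:main}. After some preparation in Section~\ref{s:sol}, Theorems~\ref{t:blowup} and~\ref{t:generic} are proved in Sections~\ref{s:blowup} and~\ref{s:generic}.

\section{Density-flux identities}\label{s:df}

\subsection{Multilinear forms and their majorants}
An $n$-linear form $L$ with symbol $\ell$ takes $(e^{ix\xi_1},e^{-ix\xi_2},e^{ix\xi_3},\dots)$ to $\ell(\xi)e^{ix\Delta^n\xi}$, where
\[
\Delta^n\xi=\xi_1-\xi_2+\xi_3-\cdots,\qquad\Delta^n\xi^2=\xi_1^2-\xi_2^2+\xi_3^2-\cdots.
\]
We write $L(u)=L(u,\bar u,u,\dots)$ and $\diam\xi=\max|\xi_i-\xi_j|$. The \emph{diagonal} is the line $\diam\xi=0$. A symbol is \emph{regular} if it is bounded together with all its derivatives. We set $\bM=\|u\|_{L^2}^2$, $D=-i\partial$ and $\la f,g\ra=\Re\int f\bar g$. The scales $\mu,\nu,\mu_0$ are powers of two.

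We fix three even real functions:
\begin{itemize}
\item $\psi\in C_0^\infty(-1,1)$ with $\sum_k\psi(\xi-k)^2=1$;
\item $\chi\in C_0^\infty(-2,2)$ with $\chi=1$ in $[-1,1]$;
\item $w\approx\la x\ra^{-2}$ with $\int w=1$ and $\hat w$ supported in $[-\frac18,\frac18]$, for instance a Fej\'er kernel convolved with a Gaussian.
\end{itemize}
With $w_\mu(x)=\mu w(\mu x)$ we define
\begin{equation}\label{def-f}
u_k^\mu=\psi(D/\mu-k)u,\qquad f_k^\mu=(w_\mu*|u_k^\mu|^2)^{\frac12},
\end{equation}
omitting $\mu$ when $\mu=1$. Then
\begin{equation}\label{f-basic}
\sum_k\int(f_k^\mu)^2dx=\bM,\qquad\sum_k(f_k^\mu)^2\lesssim\mu\bM,\qquad w_\mu*(f_k^\mu)^2\approx(f_k^\mu)^2 .
\end{equation}
Suppose that $|\partial^\alpha\ell|\lesssim_\alpha A_{\bk}\mu^{-|\alpha|}$ in the cube $\prod[\mu k_j-\mu,\mu k_j+\mu]$, for each $\bk\in\Z^n$. The kernel of $\ell\prod\psi(\xi_j/\mu-k_j)$ is then $O(A_\bk\prod w_\mu(x_j))$. Since $u=\sum_k\psi(D/\mu-k)u_k^\mu$, the Cauchy--Schwarz inequality gives
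\begin{equation}\label{majorant}
|L(u)|\lesssim\sum_{\bk}A_{\bk}f_{k_1}^\mu\cdots f_{k_n}^\mu .
\end{equation}
Only the terms with $|\Delta^n\bk|\le n$ contribute to $\int L(u)\,dx$. In the same way we get $|u_k|+|(D-k)u_k|\lesssim f_k$.

\subsection{Local solutions}\label{s:local}
We use the local result of \cite[Section 3]{IT1}: under (H1), each small $u_0\in L^2$ yields a solution in $C([0,1];L^2)$, which is unique in a ball of an auxiliary space and depends on $u_0$ in a Lipschitz fashion.

For smoother data, we apply \eqref{majorant} with different entries and use $\sum_kf_k\lesssim\|u\|_{H^1}$. By duality,
\begin{equation}\label{tri}
\|C(v_1,\bar v_2,v_3)\|_{L^2}\lesssim\|v_1\|_{L^2}\|v_2\|_{H^1}\|v_3\|_{H^1},
\end{equation}
and likewise with the roles of the entries permuted. Hence $C$ is bounded on $H^1$, and \eqref{nls} is locally well-posed for all $H^1$ data. Derivatives distribute by the Leibniz rule, and a factor $x$ can be moved onto an entry at the price of differentiating the symbol. Therefore Schwartz data yields a Schwartz solution for as long as the $H^1$ norm stays bounded. This is the case while the $L^2$ norm stays small, as one sees by applying the Lipschitz dependence to $u$ and its translates. All computations below are for Schwartz solutions.

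\subsection{Lattice sums}
For $\xi\in\R^6$ and $1\le j\le4$, let $\xi^{(j)}\in\R^4$ be obtained by replacing the three entries $\xi_j,\xi_{j+1},\xi_{j+2}$ by the single entry $\xi_j-\xi_{j+1}+\xi_{j+2}$. We define weights on $\R^4$ and on $\R^6$ by
\[
e(\xi)=\la\xi_1-\xi_2\ra^{-1}\la\xi_2-\xi_3\ra^{-1},\qquad e^+(\xi)=\sum_{j=1}^4e(\xi^{(j)}).
\]
For a nonnegative sequence $f$, with $\ell^2$ norm $\|f\|$, we put
\[
d_{l,N}=\sum_{|j-l|\ge N}|j-l|f_j^2,\qquad d=\sum_lf_l^2\,d_{l,4}.
\]
Below $\sum'$ denotes a sum over $|\Delta^n\bk|\le8$, and $|\bk-l|=\max_j|k_j-l|$.

\begin{lemma}\label{l:sums}
For nonnegative sequences, $l\in\Z$ and $N\ge100$ we have
\begin{align}
\sideset{}{'}\sum_{\bk}e(\bk)f^1_{k_1}f^2_{k_2}f^3_{k_3}f^4_{k_4}&\lesssim\prod_j\|f^j\|,\label{sum-a}\\
\sideset{}{'}\sum_{|\bk-l|\ge N-3}\big(1+|\bk-l|\,e(\bk)\big)f_{k_1}\cdots f_{k_4}&\lesssim\|f\|^2d_{l,N/4},\label{sum-b}\\
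\sideset{}{'}\sum_{\diam\bk\ge98}e^+(\bk)f_{k_1}\cdots f_{k_6}&\lesssim\|f\|^2d.\label{sum-c}
\end{align}
\end{lemma}

\begin{proof}
In the region $|k_2-k_3|\le|k_1-k_2|$, the sum of $e(\bk)$ is $O(1)$ when either of the pairs $(k_1,k_2)$, $(k_3,k_4)$ is fixed. The Cauchy--Schwarz inequality then gives \eqref{sum-a} there. In the other region we use the pairs $(k_2,k_3)$, $(k_1,k_4)$.

Next, Young's inequality shows that for sequences supported in intervals of length $O(r)$,
\begin{equation}\label{young}
\|f^1*f^2*f^3\|\lesssim r\|f^1\|\|f^2\|\|f^3\|.
\end{equation}
In \eqref{sum-b}, at least two entries of $\bk$ are at distance at least $\frac13(|\bk-l|-8)\ge\frac14(|\bk-l|+3)$ from $l$. By \eqref{sum-a} and \eqref{young}, the range $r\le|\bk-l|<2r$ contributes at most a multiple of
\[
r\|f\|^2\sum_{\max(r,N)/4\le|j-l|<2r}f_j^2 .
\]
Summing over dyadic $r$ gives \eqref{sum-b}.

For \eqref{sum-c}, choose $l$ so that $\|f\|^2d_{l,4}\le d$. Now $|\bk-l|\ge49$, so two entries are at distance at least $\frac15(|\bk-l|-8)\ge\frac16|\bk-l|$ from $l$. We apply \eqref{young} to the three contracted entries, and then \eqref{sum-a}. The range $r\le|\bk-l|<2r$ contributes at most a multiple of $r\|f\|^4\sum f_j^2$, with the sum over $\max(r/6,4)\le|j-l|<2r$. The total is $O(\|f\|^4d_{l,4})$.
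\end{proof}

\subsection{The conservation of mass}
If $B$ is a quartic form, then $\partial_tB(u)$ is the sum of the quartic form with symbol $-i\Delta^4\xi^2\,b$ and of the six-linear form $B^+(u)$ with symbol
\begin{equation}\label{bplus}
b^+(\xi)=\sum_{j=1,3}-ic(\xi_j,\xi_{j+1},\xi_{j+2})\,b(\xi^{(j)})+\sum_{j=2,4}i\bar c(\xi_j,\xi_{j+1},\xi_{j+2})\,b(\xi^{(j)}).
\end{equation}
The correction in the next lemma is essentially that of \cite{IT1}. The last assertion is the cancellation we need.

\begin{lemma}\label{l:mass}
Let $m(\xi)$ be real and regular. There is a real quartic form $B_m$, with symbol supported in $|\Delta^4\xi|\le2$ and satisfying $|\partial^\alpha b_m|\lesssim e$, so that
\begin{equation}\label{mass-id}
\frac d{dt}\bM_m^\sharp=\int B_m^+(u)\,dx,\qquad\bM_m^\sharp:=\la m(D)u,u\ra+\int B_m(u)\,dx .
\end{equation}
The symbol $b_m^+$ vanishes on the diagonal. Its symmetrization in the odd and in the even variables agrees, on $\Delta^6\xi=0$, with a symbol $r_m$ which is regular for $\diam\xi\le200$ and vanishes to second order on the diagonal.
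\end{lemma}

\begin{proof}
The derivative of $\la m(D)u,u\ra$ is the integral of a quartic form whose symbol on $\Delta^4\xi=0$ is
\begin{multline*}
c_m=\frac1{2i}\big[m(\xi_4)c(\xi_1,\xi_2,\xi_3)+m(\xi_2)c(\xi_1,\xi_4,\xi_3)\\
-m(\xi_1)\bar c(\xi_2,\xi_3,\xi_4)-m(\xi_3)\bar c(\xi_2,\xi_1,\xi_4)\big].
\end{multline*}
On $\R^4$ we use as coordinates the average frequency $\xi_{avg}$ and
\[
\sigma=\Delta^4\xi,\qquad p=\tfrac12(\xi_1-\xi_2-\xi_3+\xi_4),\qquad q=\tfrac12(\xi_1+\xi_2-\xi_3-\xi_4).
\]
Then $\Delta^4\xi^2=2\xi_{avg}\sigma+2pq$. On $\sigma=0$ we have $p=\xi_1-\xi_2$ and $q=\xi_2-\xi_3$, so by (H2) the symbol $c_m$ vanishes where $pq=0$. By Taylor's formula,
\[
b_m=\chi(\sigma)\,\frac{c_m(\xi_{avg},p,q)}{2ipq}
\]
is smooth, with all derivatives $O(\la p\ra^{-1}\la q\ra^{-1})$. This choice cancels the quartic terms, and \eqref{mass-id} follows.

On the diagonal, \eqref{bplus} reads $b_m^+=4b_m\Im c=0$. Let $r$ be the symmetrization of $b_m^+$. On the diagonal its three derivatives in the odd variables are equal, and so are the three in the even variables. The sum of all six is zero, since $r$ vanishes along the diagonal. Hence $r_m=r-(\partial_1r)(\xi_1,\dots,\xi_1)\,\Delta^6\xi$ vanishes there to second order.
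\end{proof}

For $m=1$ we write simply $B$ and $\bM^\sharp$. For $m=\psi(\xi-k)^2$ we write $B_k$, and set
\[
\ms_k=|u_k|^2+B_k(u),\qquad P_k=2\Re\big(\bar u_k(D-k)u_k\big)=O(f_k^2).
\]

\subsection{Frequency localized density-flux identities}

\begin{lemma}\label{l:df}
There are real quartic forms $F_k,H_k$ so that
\begin{equation}\label{df}
(\partial_t+2k\partial_x)\ms_k+\partial_x(P_k+F_k(u))=H_k(u)+B_k^+(u).
\end{equation}
The spectrum of $H_k(u)$ is disjoint from $(-1,1)$. The symbols of $F_k$ are uniformly regular, and the symbols of both $F_k$ and $B_k$ are supported in
\begin{equation}\label{supp}
\{|\Delta^4\xi|\le2,\ \min_j|\xi_j-k|\le2\}.
\end{equation}
\end{lemma}

\begin{proof}
We have $(\partial_t+2k\partial_x)|u_k|^2+\partial_xP_k=2\Im(\bar u_k\,\psi(D-k)C(u))$. The symmetrized symbol $\tilde c_k$ of the right hand side is regular and supported in $\min_j|\xi_j-k|\le1$. Its restriction $\tilde c_k^0$ to $\sigma=0$ is $c_m$ with $m=\psi(\xi-k)^2$. The quartic part of $(\partial_t+2k\partial_x)B_k$ has symbol $-\chi(\sigma)\tilde c_k^0-2i\sigma(\xi_{avg}-k)b_k$. Thus \eqref{df} holds if $F_k$ and $H_k$ have the symbols
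\[
2(\xi_{avg}-k)b_k+i\chi(\sigma)\frac{\tilde c_k-\tilde c_k^0}\sigma,\qquad\text{respectively}\qquad(1-\chi(\sigma))\tilde c_k .
\]
The first is regular because $|\xi_{avg}-k|\lesssim\la p\ra\la q\ra$ in the set \eqref{supp}.
\end{proof}

By \eqref{f-basic}, \eqref{majorant} and \eqref{sum-a} we have
\begin{equation}\label{B-small}
\|B(u)\|_{L^1}+\sum_k\|B_k(u)\|_{L^1}\lesssim\bM^2 .
\end{equation}

\section{Interaction Morawetz bounds}\label{s:Mor}

We measure the transversal interactions at frequency scale $\mu$ by
\[
\bJ_\mu=\mu\sum_{|k-l|\ge4}|k-l|\int(f_k^\mu f_l^\mu)^2dx .
\]
Given a lowest scale $\mu_0\le1$, we put
\[
\bJ=\mu_0^4\bM^2+\sum_{\mu_0\le\mu\le1}\mu^2\bJ_\mu .
\]
The goal of this section is the following fixed time inequality.

\begin{proposition}\label{p:Mor}
There are a constant $\kappa_0>0$ and, for each $\mu_0\le1$, a functional $\bI(u)$ so that solutions to \eqref{nls} with $\bM\le\kappa_0\mu_0$ satisfy
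\begin{equation}\label{Mor}
|\bI|\lesssim\bM^2,\qquad\bJ\le\frac d{dt}\bI+O(\mu_0^4\bM^2).
\end{equation}
The constants do not depend on $\mu_0$.
\end{proposition}

\subsection{Six-linear bounds}
On $\R^6$ let $\chi_0(\xi)=\prod_{i<j}\chi((\xi_i-\xi_j)/100)$. This equals $1$ for $\diam\xi\le100$, and $0$ for $\diam\xi\ge200$. It splits each six-linear form into a \emph{near} and a \emph{far} part. By \eqref{f-basic}, \eqref{majorant}, \eqref{bplus} and \eqref{sum-c},
\begin{equation}\label{far}
\|B^{+,far}(u)\|_{L^1}+\sum_k\|B_k^{+,far}(u)\|_{L^1}\lesssim\bM\bJ_1 .
\end{equation}
Here we used \eqref{supp} to see that each cube occurs for only boundedly many $k$. The near parts are estimated using smaller scales.

\begin{lemma}\label{l:near}
Let $\mu_0\le\mu\le1$. Consider six-linear symbols supported in $\diam\xi\le200\mu$, whose derivatives of order $\alpha$ are $O(\mu^{-|\alpha|})$.

(a) If such a symbol $\ell$ vanishes to order $\gamma\in\{0,2\}$ on the diagonal, then
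\[
\Big|\int L(u)\,dx\Big|\lesssim\mu^{-\gamma}\mu_0^{\gamma-2}\,\bM\bJ .
\]

(b) If such symbols $\ell_k$ vanish on the diagonal and are supported within distance $O(\mu)$ of $(\mu k,\dots,\mu k)$, then
\[
\sum_k\|L_k(u)\|_{L^1}\lesssim\frac{\log(2\mu/\mu_0)}{\mu\mu_0}\,\bM\bJ .
\]
\end{lemma}

\begin{proof}
In (b) we set $\gamma=1$. We split the symbols using
\[
\chi_0(\xi/2\mu)=\chi_0(\xi/\mu_0)+\sum_{\mu_0\le\nu\le\mu}\big[\chi_0(\xi/2\nu)-\chi_0(\xi/\nu)\big].
\]
By \eqref{majorant} and \eqref{f-basic}, the first piece contributes at most a multiple of
\[
(\mu_0/\mu)^\gamma\sum_k\int(f_k^{\mu_0})^6dx\lesssim(\mu_0/\mu)^\gamma\mu_0^2\bM^3\le\mu^{-\gamma}\mu_0^{\gamma-2}\bM\bJ .
\]
To the piece indexed by $\nu$ we apply \eqref{majorant} at scale $\nu$, with $A_\bk=(\nu/\mu)^\gamma$ and $98\le\diam\bk\le402$.

In (a) we may also assume that $|\Delta^6\bk|\le6$. Since $e^+(\bk)\approx1$, the bounds \eqref{sum-c} and \eqref{f-basic} show that this piece contributes $O((\nu/\mu)^\gamma\bM\bJ_\nu)$. Summation in $\nu$ proves (a).

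Applying (a) at scale $\nu$, with $\gamma=0$ and the symbol $\sum_k\prod_j\psi(\xi_j/\nu-k)$, we obtain
\[
\sum_k\int(f_k^\nu)^6dx\le\sum_k\int|u_k^\nu|^6dx\lesssim\mu_0^{-2}\bM\bJ .
\]
In (b), each $\bk$ has two entries at distance at least $4$. By the Cauchy--Schwarz inequality and \eqref{f-basic}, the piece indexed by $\nu$ contributes at most a multiple of
\[
\frac\nu\mu\Big(\frac{\bJ_\nu}\nu\Big)^{\frac12}\Big(\sum_k\int(f_k^\nu)^8dx\Big)^{\frac12}
\lesssim\frac\nu\mu(\bM\bJ_\nu)^{\frac12}(\mu_0^{-2}\bM\bJ)^{\frac12}\le\frac{\bM\bJ}{\mu\mu_0}.
\]
Summation in $\nu$ proves (b).
\end{proof}

\subsection{Proof of Proposition~\ref{p:Mor}}
Let $K\ge512$ be a large power of two, and let $\tilde\bJ_\mu$ be the part of $\bJ_\mu$ where $|k-l|\ge K$.

\step{1} The unit scale. Assume that $\bM\le1$. With $W(x)=\int_{-\infty}^xw$ we define
\[
\bI^0=\sum_{k-l\ge K}\iint W(x-y)\ms_k(x)\ms_l(y)\,dxdy .
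\]
By \eqref{B-small} we have $\sum_k\|\ms_k\|_{L^1}\lesssim\bM$, so $|\bI^0|\lesssim\bM^2$. We differentiate $\bI^0$ using \eqref{df}. The terms $H_k$ do not contribute, due to the support of $\hat w$. Hence
\begin{multline*}
\frac d{dt}\bI^0=\sum_{k-l\ge K}\iint w(x-y)\big[2(k-l)\ms_k(x)\ms_l(y)+(P_k+F_k)(x)\ms_l(y)\\
-\ms_k(x)(P_l+F_l)(y)\big]dxdy+O\Big(\bM\sum_k\|B_k^+\|_{L^1}\Big).
\end{multline*}
We sort the double integral by homogeneity.

Since $w*w\approx w$, the quartic term $2(k-l)|u_k(x)|^2|u_l(y)|^2$ has a positive contribution comparable to $(k-l)\int f_k^2f_l^2$. The quartic terms containing $P_k$ or $P_l$ contribute $O(\int f_k^2f_l^2)$. We now fix $K$ so large that the quartic part is $\gtrsim\tilde\bJ_1$.

For the other terms we set $E_{kl}=|k-l||B_k|+|F_k|$. By \eqref{majorant}, \eqref{supp} and \eqref{sum-b}, we have the pointwise bound
\begin{equation}\label{Ekl}
\sum_{k:\,|k-l|\ge N}E_{kl}\lesssim\bM\,d_{l,N/4},\qquad N\ge100.
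\end{equation}
Thus the six-linear terms are bounded by a multiple of
\[
\sum_{|k-l|\ge K}\iint w(x-y)E_{kl}(x)f_l^2(y)\,dxdy\lesssim\bM\sum_l\int d_{l,4}f_l^2\,dx=\bM\bJ_1 .
\]
For the eight-linear terms we use \eqref{Ekl} twice:
\[
\sum_{|k-l|\ge K}E_{kl}(x)|B_l(y)|\lesssim\bM\sum_{|j-l|\ge K/4}f_j^2(x)\,|j-l|\,|B_l(y)|\lesssim\bM^2\sum_jf_j^2(x)\,d_{j,4}(y).
\]
Their contribution is therefore $O(\bM^2\bJ_1)$. Using also \eqref{far}, we conclude that a constant multiple $\bI_1$ of $\bI^0$ satisfies
\begin{equation}\label{Mor-unit}
\tilde\bJ_1\le\frac d{dt}\bI_1+O\Big(\bM\bJ_1+\bM\sum_k\|B_k^{+,near}\|_{L^1}\Big).
\end{equation}

\step{2} Rescaling. For $\mu_0\le\mu\le1$, the function $\tilde u=\mu^{-1}u(t/\mu^2,x/\mu)$ solves \eqref{nls} with the symbol $c(\mu\xi)$, which satisfies (H1) and (H2) uniformly. We have $\bM(\tilde u)=\bM/\mu\le1$ and $\bJ_1(\tilde u)=\mu^{-4}\bJ_\mu$, and similarly for $\tilde\bJ$. Let $\bI_\mu=\mu^2\bI_1(\tilde u)$, where $\bI_1$ is constructed for the rescaled symbol. Then $|\bI_\mu|\lesssim\bM^2$, and \eqref{Mor-unit} becomes
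\[
\tilde\bJ_\mu\le\frac d{dt}\bI_\mu+O\Big(\frac\bM\mu\bJ_\mu+\frac\bM{\mu^2}\sum_k\|L_k(u)\|_{L^1}\Big),\qquad\ell_k(\xi)=(\chi_0b_k^+)(\xi/\mu).
\]
By Lemma~\ref{l:mass} and \eqref{supp}, the symbols $\ell_k$ are as in Lemma~\ref{l:near}(b). We multiply by $\mu^2$ and sum. Since $\sum_{\mu\ge\mu_0}\mu^{-1}\log(2\mu/\mu_0)\lesssim\mu_0^{-1}$, this yields
\begin{equation}\label{Mor-sum}
\sum_{\mu_0\le\mu\le1}\mu^2\tilde\bJ_\mu\le\frac d{dt}\sum_{\mu_0\le\mu\le1}\mu^2\bI_\mu+O\Big(\frac\bM{\mu_0}\bJ\Big).
\end{equation}

\step{3} Comparison of scales. We have $u_j^{K\mu}=\psi(D/K\mu-j)\sum_{|k-Kj|\le K}\psi(D/\mu-k)u_k^\mu$ and $w_{K\mu}\approx w_\mu$. Therefore
\[
(f_j^{K\mu})^2\lesssim\sum_{|k-Kj|\le K}(f_k^\mu)^2 .
\]
Indices $j$ at distance at least $4$ correspond to indices $k$ at distance at least $2K$, so $\bJ_{K\mu}\lesssim\tilde\bJ_\mu$. For the boundedly many scales $\mu_0\le\mu<K\mu_0$ we use instead the bound $\bJ_\mu\lesssim\tilde\bJ_\mu+\mu^2\bM^2$, which follows from \eqref{f-basic}. Altogether,
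\[
\bJ\lesssim\sum_{\mu_0\le\mu\le1}\mu^2\tilde\bJ_\mu+\mu_0^4\bM^2 .
\]
If $\kappa_0$ is small then the error in \eqref{Mor-sum} can be absorbed. We obtain \eqref{Mor}, with $\bI$ a constant multiple of $\sum\mu^2\bI_\mu$. \qed

\section{Long time energy estimates}\label{s:energy}

Here we prove Theorem~\ref{t:main}. The transformation $u\to\bar u(-t,-x)$ replaces $c$ by $\bar c$, so it suffices to consider $t\ge0$. Assume first that $u_0$ is Schwartz, and make the bootstrap assumption $\bM\le4\epsilon^2$ in $[0,T]$. Choose $\mu_0\approx\epsilon^2$ with $4\epsilon^2\le\kappa_0\mu_0$. Integrating \eqref{Mor} gives
\begin{equation}\label{J-int}
\int_I\bJ\,dt\lesssim\epsilon^4+\epsilon^{12}|I|,\qquad I\subset[0,T].
\end{equation}
Next we use \eqref{mass-id} with $m=1$. The far part of $B^+$ is bounded by \eqref{far}. In the integral of the near part we may replace the symbol by $\chi_0r_m$, and apply Lemma~\ref{l:near}(a) with $\mu=1$ and $\gamma=2$. This gives
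\[
\Big|\frac d{dt}\bM^\sharp\Big|\lesssim\bM\bJ .
\]
Hence $|\bM^\sharp(t)-\bM^\sharp(0)|\lesssim\epsilon^6+\epsilon^{14}t$ by \eqref{J-int}, and \eqref{main-mass} follows from \eqref{B-small}. If $T\le\kappa\epsilon^{-12}$ with $\kappa$ small, then $\bM\le2\epsilon^2$ in $[0,T]$, which closes the bootstrap. The bound \eqref{main-bi} is contained in \eqref{J-int}, as $|u_k|\lesssim f_k$.

For general $u_0$ we take Schwartz approximations of norm at most $\epsilon$. By the local theory, applied on consecutive unit intervals, the corresponding solutions converge in $C(I_\epsilon;L^2)$ to the solution with data $u_0$. The bounds (i) and (ii) pass to the limit. Finally, (iii) follows by applying Theorem~\ref{t:IT}, with $2\epsilon$ in place of $\epsilon$, on boundedly many subintervals of $I$. \qed

\section{Solitons and the linearized flow}\label{s:sol}

\subsection{Conjugation to the free flow}
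Let $Q=\sech y$, $\tau=\tanh y$ and $\Lambda=1+y\partial$. The linearization of $iU_{yy}-iU+2i|U|^2U$ at $Q$ is
\[
\cH v=L_-\Im v-iL_+\Re v,\qquad L_-=L_0-2Q^2,\quad L_+=L_0-6Q^2,\quad L_0=1-\partial^2 .
\]
We recall that $L_-Q=0$, $L_-(yQ)=-2Q'$, $L_+\Lambda Q=-2Q$, and that $Q'$ spans the kernel of $L_+$. Let $\cN$ be the real span of $\Lambda Q$, $iQ$, $iyQ$ and $Q'$. Since $\la\Lambda Q,Q\ra=1$ and $\la yQ,Q'\ra=-1$, the pairing between $\cN$ and $i\cN$ is nondegenerate. The condition $v\perp i\cN$ is preserved by $\cH$.

The operator $S=\partial+\tau=Q\partial Q^{-1}$ satisfies the identities of \cite{CGNT},
\begin{equation}\label{darboux}
SS^*=L_0,\qquad S^*S=L_-,\qquad SL_+S^*=L_-^2 .
\end{equation}
Both sides of the last one equal $L_0^2+4Q\partial^2Q$, as $(Q')^2=Q^2-Q^4$. We define the real-linear operators
\[
Tv=L_0^{-2}S^2L_+\Re v+iL_0^{-1}S^2\Im v,\qquad Rz=(S^*)^2L_0^{-1}\Re z+iL_+(S^*)^2L_0^{-2}\Im z .
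\]
They preserve parity, and are bounded on all the spaces $H^{\sigma,j}=\la y\ra^{-j}H^\sigma$. We call an operator \emph{localized} if it maps $H^{\sigma,j}$ to $H^{\sigma,j'}$ for all $\sigma,j,j'$, and write $\equiv$ for equality modulo such operators.

\begin{lemma}\label{l:T}
We have $T\cH=-iL_0T$, $TR=1$ and $\ker T=\cN$. If $v\perp i\cN$ then $v=RTv$. Moreover,
\begin{equation}\label{comm}
[T,i]\equiv[T,\partial]\equiv0,\qquad[T,\Lambda]R\equiv2L_0^{-1}\tau\partial,\qquad[T,iy]R\equiv\cK:=2iL_0^{-1}\tau .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{darboux} we have $S^2L_+L_-=L_0^2S^2$ and $S^2L_+(S^*)^2=L_0^3$, which give the first two identities. The kernel of $S^2=Q\partial^2Q^{-1}$ is spanned by $Q$ and $yQ$, and $yQ$ is not in the range of $L_+$. Thus $\ker T=\cN$, and the range of $R$ is orthogonal to $i\cN$. If $v\perp i\cN$, then $v-RTv$ lies in $\cN$ and is orthogonal to $i\cN$, so it is zero.

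Modulo terms containing a Schwartz coefficient, the operators $\partial$, $\tau$, $L_0^{-1}$ commute, $\tau^2=1$, $T=L_0^{-1}S^2$ and $R=L_0^{-1}(S^*)^2$. Commutation with $i$, $\partial$, $y$ or $\Lambda$ preserves such terms and does not raise their order. From $[L_0^{-1},y]=2L_0^{-2}\partial$ and $[S^2,y]=2S$ we get
\[
[T,iy]R\equiv2iL_0^{-1}(\partial+S^*)=2iL_0^{-1}\tau .
\]
In the same way $[T,\Lambda]R\equiv2L_0^{-1}(\partial+S^*)\partial$.
\end{proof}

\subsection{The modulated equation}\label{s:mod}
Let $c(\xi,\xi,\xi)=-2\alpha(\xi)^{-2}<0$. With time dependent parameters $\lambda,\xi,\theta,x_0$ we write
\begin{equation}\label{ansatz}
u=\alpha(\xi)\lambda\,e^{i\theta+i\xi(x-x_0)}U(s,y),\qquad y=\lambda(x-x_0),\quad ds=\lambda^2dt .
\end{equation}
Then \eqref{nls} becomes
\begin{equation}\label{U-eq}
U_s=iU_{yy}-iU-iC_{\lambda,\xi}(U)-\Gamma_pU,\qquad\Gamma_p=b\Lambda+i\omega+iay+\beta\partial+a\lambda\frac{\alpha'}\alpha .
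\end{equation}
Here $C_{\lambda,\xi}$ has the symbol $\alpha^2c(\xi+\lambda\zeta_1,\xi+\lambda\zeta_2,\xi+\lambda\zeta_3)$, so that $C_{0,\xi}(U)=-2|U|^2U$. The vector $p=(b,\omega,a,\beta)$ is given by
\[
b=\frac{\lambda_s}\lambda,\qquad1+\omega=\frac{\dot\theta-\xi\dot x_0+\xi^2}{\lambda^2},\qquad a=\frac{\xi_s}\lambda,\qquad\beta=\frac{2\xi-\dot x_0}\lambda .
\]
We denote by $\Gamma_p^0$ the operator $\Gamma_p$ without its last term. The map $p\to\Gamma_p^0Q$ is an isomorphism from $\R^4$ onto $\cN$.

We will choose the parameters so that the difference $v$ between $U$ and a given profile close to $Q$ satisfies $v\perp i\cN$. By the implicit function theorem, such a choice can be continued smoothly in time for as long as $v$ is small in $L^2$. Indeed, the Jacobian is a small perturbation of the pairing between $\cN$ and $i\cN$.

\section{Optimality: blow-up}\label{s:blowup}

Here we prove Theorem~\ref{t:blowup}. Implicit constants are independent of $\delta$ and $\lambda$. The solution is even, so we take $\xi=x_0=0$, and \eqref{U-eq} reads
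\[
U_s=iU_{yy}-iU+2i|U|^2U-(b\Lambda+i\omega)U+\delta G_\lambda(U),
\]
where $G_\lambda$ has the symbol $g_n(\lambda\zeta)$. Let $k_\lambda(r)=(2\lambda)^{-1}e^{-|r|/\lambda}$. The measure
\[
\pi_\lambda=\delta_0-k_\lambda=-\lambda^2k_\lambda''
\]
has Fourier transform $\vartheta(\lambda\,\cdot)$. Set $\pi_\lambda'=\pi_\lambda$ if $n=4$, and $\pi_\lambda'=\delta_0$ if $n=2$. Up to a symmetrization which does not affect $G_\lambda(U)$, we have
\begin{equation}\label{G-kernel}
G_\lambda(v_1,\bar v_2,v_3)(y)=\iint v_1(y-r)\,\bar v_2(y-r-r')\,v_3(y-r')\,d\pi_\lambda(r)\,d\pi_\lambda'(r').
\end{equation}
The effective size of the perturbation is
\[
\eta=\delta\min(1,\lambda^n).
\]

\begin{lemma}\label{l:G}
(a) The function $G_\lambda(Q)$ is real and even, and $\delta\la G_\lambda(Q),Q\ra\approx\eta$. Both $\delta G_\lambda(Q)$ and $\delta\lambda\partial_\lambda G_\lambda(Q)$ are $O(\eta)$ in the Schwartz space $\cS$.

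(b) The form $G_\lambda$ is uniformly bounded on $H^1$. If one of its entries is measured in $H^{1,1}$, then it is uniformly bounded with values in $H^{1,1}$.

(c) For $\lambda\le1$ and all $\sigma$, the linearization $\delta G_\lambda'(Q)$ has norm $O(\delta)$ from $H^{\sigma,-2}$ to $H^{\sigma,2}$, and norm $O(\eta)$ from $H^{\sigma+4,-2}$ to $H^{\sigma,2}$.
\end{lemma}

\begin{proof}
(a) The integrand in \eqref{G-kernel} is now a Schwartz function of $(y,r,r')$, and $\lambda\partial_\lambda$ acts on it as $r\partial_r+r'\partial_{r'}$. The measures have total variation at most $2$, and integration by parts using $\pi_\lambda=-\lambda^2k_\lambda''$ produces the factor $\lambda^n$. The lower bound follows from Plancherel's theorem, since $\hat Q>0$ and $g_n(\lambda\zeta)\ge\min(1,\lambda^n)g_n(\zeta)\ge0$.

(b) The first claim is clear from \eqref{G-kernel}. A factor $y$ can be moved onto any entry, at the price of multiplying one of the measures by its variable. The density of $r\,d\pi_\lambda(r)$ is bounded by $1$, so by the Cauchy--Schwarz inequality in $r$ the resulting form is uniformly bounded on $L^2$. By the Leibniz rule it is also bounded on $H^1$. The same applies to $r'$.

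(c) For fixed $r,r'$, the operator translates $v$ or $\bar v$ and multiplies it by two translates of $Q$. Its norm from $H^{\sigma,-2}$ to $H^{\sigma,2}$ grows at most polynomially in $r,r'$, while all moments of the measures are bounded for $\lambda\le1$. For the second bound we first integrate by parts as in (a).
\end{proof}

We write $U=Q+v$ with $v\perp i\cN$, starting from $\lambda=\lambda_0$ and $v=0$. Then
\begin{equation}\label{v-eq}
v_s=\cH v-(b\Lambda+i\omega)(Q+v)+\delta G_\lambda(Q)+\delta G_\lambda'(Q)v+N_2(v)+N_3(v).
\end{equation}
By Lemma~\ref{l:G}(b), the quadratic and cubic terms satisfy $\|N_2(v)\|_{H^{1,1}}\lesssim\|v\|_{H^1}^2$ and $\|N_3(v)\|_{H^1}\lesssim\|v\|_{H^1}^3$. To remove the source term we define
\[
\Phi=-i\delta L_0^{-1}TG_\lambda(Q),\qquad z=Tv-\Phi,\qquad X=\|z\|_{H^1},\qquad Y=\|z_y\|_{H^{0,-2}},
\]
where $\|z\|_{H^1}^2=\la L_0z,z\ra$. Fix an absolute constant $C_*$ with $\|\Phi\|_{H^1}\le C_*\eta$. Initially $X\le C_*\eta$, and we make the bootstrap assumption
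\begin{equation}\label{boot}
X\le4C_*\eta .
\end{equation}
This implies that $v=R(z+\Phi)$ is $O(\eta)$ in $H^1$.

\step{1} The equations for $\lambda$ and $z$. Pairing \eqref{v-eq} with $Q$ and $i\Lambda Q$, and using Lemma~\ref{l:G}, we obtain
\begin{equation}\label{b-eq}
b=\delta\la G_\lambda(Q),Q\ra+O(\eta^2)\approx\eta,\qquad\omega=O(\eta^2).
\end{equation}
In particular $\lambda$ and $\eta$ are nondecreasing.

Let $\cB=\delta TG_\lambda'(Q)R$ and $\Pi=1-L_0^{-2}$. For $\lambda\ge1$, the operator $\cB$ has norm $O(\eta)$ from $H^1$ to $H^{1,1}$ by Lemma~\ref{l:G}(b), and we set $F_1=0$. For $\lambda<1$, the same bound holds for
\[
\cB-\Pi\cB\Pi=L_0^{-2}\cB+\Pi\cB L_0^{-2}
\]
by Lemma~\ref{l:G}(c), and we set $F_1=\Pi\cB\Pi z$. Since $\Pi$ is the product of $\partial$ and a smooth multiplier of order $-1$, we have $\|\Pi z\|_{H^{1,-2}}\lesssim Y$. Hence in both cases
\begin{equation}\label{F1}
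\|F_1\|_{H^{1,2}}\lesssim\delta Y,\qquad|\la F_1,z\ra_{H^1}|\lesssim\delta Y^2 .
\end{equation}
Applying $T$ to \eqref{v-eq} and using Lemma~\ref{l:T}, we arrive at
\begin{equation}\label{z-eq}
z_s=-iL_0z-b(\Lambda+2L_0^{-1}\tau\partial)z+F_1+F_2+F_3,
\end{equation}
with
\[
\|F_2\|_{H^{1,1}}\lesssim\eta^2,\qquad\|F_3\|_{H^1}\lesssim\eta^3 .
\]
Here $F_3=TN_3-\omega T(iv)$. The term $F_2$ collects $TN_2$, $\cB z-F_1$, the localized part of $b[T,\Lambda]Rz$, and the terms involving $\Phi$. The latter are $b\Lambda\Phi$, $b\lambda\partial_\lambda\Phi$, $b[T,\Lambda]R\Phi$ and $\cB\Phi$.

\step{2} The energy estimate. We have
\[
2\la\Lambda z,z\ra_{H^1}\ge X^2,\qquad\la2L_0^{-1}\tau\partial z,z\ra_{H^1}=-\int Q^2|z|^2dy .
\]
Therefore \eqref{z-eq} yields
\[
\frac d{ds}X^2\le-bX^2+O\big(\eta^2\|z\|_{H^{1,-1}}+\delta Y^2+\eta^4\big).
\]
For $\rho\ge1$, the fundamental theorem of calculus gives $\sup_{|y|\le\rho}|z|\lesssim\rho^{-1/2}X+\rho^{5/2}Y$. Treating $|y|\le\rho$ and $|y|>\rho$ separately, we get
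\begin{equation}\label{interp}
\|z\|_{H^{1,-1}}\lesssim\rho^{-\frac12}X+\rho^{\frac52}Y .
\end{equation}

\step{3} The virial estimate. The function $\tilde z=L_0^{-1/2}z_y$ is odd, with $\|\tilde z\|_{H^1}\le X$ and $\|\tilde z\|_{H^{1,-2}}\approx Y$. By \eqref{z-eq} and \eqref{boot} it solves
\[
\tilde z_s=-iL_0\tilde z-b\Lambda\tilde z+f,\qquad f=L_0^{-\frac12}\partial F_1+O_{L^2}(\eta^2).
\]
Let $\phi=y/(1+|y|)$ and $V=\int\phi\,\Im(\bar{\tilde z}\tilde z_y)\,dy$, so that $|V|\le X^2$. Since $\tilde z(0)=0$, we have
\[
\frac d{ds}V=\int\frac{2|\tilde z_y|^2}{(1+|y|)^2}-\frac{3|\tilde z|^2}{(1+|y|)^4}\,dy+\int\Im\big(\bar f(2\phi\tilde z_y+\phi'\tilde z)\big)dy+O(bX^2).
\]
Hardy's inequality gives $\int(1+|y|)^{-4}|\tilde z|^2\le\frac49\int(1+|y|)^{-2}|\tilde z_y|^2$, so the first integral is $\gtrsim Y^2$. By \eqref{F1}, the other terms are $O(\delta Y^2+\eta^3)$. Thus for small $\delta$ and some absolute constant $\kappa_1>0$,
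\[
\frac d{ds}V\ge\kappa_1Y^2-O(\eta^3).
\]

\step{4} Conclusion. Let $\bE=X^2-\delta^{1/2}V$, so that $\frac12X^2\le\bE\le2X^2$. We combine the last two steps, using \eqref{interp} with $\rho=\delta^{-1/11}$. The terms containing $Y$ are absorbed by $\kappa_1\delta^{1/2}Y^2$. As $\eta\le\delta$, we are left with
\[
\frac d{ds}\bE\le-bX^2+O\big(\eta^3(\rho^{-\frac12}+\rho^5\delta^{\frac12})\big)=-bX^2+O(\delta^{\frac1{22}}\eta^3).
\]
By \eqref{b-eq}, for small $\delta$ this is negative whenever $\bE\ge2C_*^2\eta^2$. Since $\eta$ is nondecreasing, the initial bound $\bE\le2C_*^2\eta^2$ persists. Hence $X\le2C_*\eta$, which improves \eqref{boot}.

It follows that the solution exists for as long as $\lambda$ is finite, with $\|u\|_{L^2}^2\approx\lambda$ and
\[
\dot\lambda=b\lambda^3\approx\delta\min(\lambda^{3+n},\lambda^3).
\]
Therefore $\lambda$ tends to infinity at a time $T_*\approx\delta^{-1}\lambda_0^{-2-n}\approx\delta^{-1}\epsilon^{-4-2n}$. \qed

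\section{Optimality: generic flows}\label{s:generic}

Here we prove Theorem~\ref{t:generic}. Throughout $c\in\cF$, and constants may depend on $c$.

\subsection{Approximate solitons}
We look for a profile and for modulation speeds of the form
\[
U_{\lambda,\xi}=Q+\sum_{j=1}^{20}\lambda^jU_j(\xi),\qquad p_{\lambda,\xi}=\sum_{j=1}^{20}\lambda^jp_j(\xi),\qquad p_j=(b_j,\omega_j,a_j,\beta_j).
\]
With $\tilde\Gamma_p=\Gamma_p+b\lambda\partial_\lambda+a\lambda\partial_\xi$, we ask that
\begin{equation}\label{app}
i\partial^2U_{\lambda,\xi}-iU_{\lambda,\xi}-iC_{\lambda,\xi}(U_{\lambda,\xi})-\tilde\Gamma_{p_{\lambda,\xi}}U_{\lambda,\xi}=O_{\cS}(\lambda^{21}).
\end{equation}

\begin{lemma}\label{l:app}
There are $U_j\in\cS$ and $p_j$ for which \eqref{app} holds. They are bounded together with their $\xi$ derivatives, and depend continuously on $c\in\cF$. The function $U_1$ is odd, and
\[
\omega_1=b_1=b_2=b_3=a_1=a_2=0 .
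\]
\end{lemma}

\begin{proof}
The forms $C_{\lambda,\xi}$ act on $\cS$ and depend smoothly on $\lambda,\xi$, up to $\lambda=0$. At order $\lambda^j$ the equation is
\begin{equation}\label{order-j}
\cH U_j-\Gamma_{p_j}^0Q=F_j,
\end{equation}
where $F_j\in\cS$ is determined by $c$ and the previous terms. We take $U_j=RiL_0^{-1}TF_j$. Then $\cH U_j-F_j\in\ker T=\cN$, and this determines $p_j$. The source $F_1$ comes from the linear part of the symbol, so it is odd. Hence $U_1$ is odd and $b_1=\omega_1=0$.

Now let $u$ be given by \eqref{ansatz}, with $U=U_{\lambda,\xi}$ and with parameters evolving according to $p=p_{\lambda,\xi}$. It solves \eqref{nls} up to an error $O_{L^2}(\lambda^{20})$. By \eqref{sum-a}, the terms of the functional $\bM_m^\sharp$ in Lemma~\ref{l:mass} are bounded multilinear forms on $L^2$. The second order vanishing of $r_m$ therefore gives
\[
\frac d{dt}\bM_m^\sharp(u)=O(\lambda^7).
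\]
On the other hand $\bM_m^\sharp(u)=\lambda\Psi_m(\lambda,\xi)$, where $\Psi_m$ is smooth and $\Psi_m(0,\xi)=2\alpha(\xi)^2m(\xi)$. Hence
\[
b\,(\Psi_m+\lambda\partial_\lambda\Psi_m)+\lambda a\,\partial_\xi\Psi_m=O(\lambda^4).
\]
Taking $m=1$ and $m=\arctan$ we obtain a linear system for $(b,\lambda a)$, whose determinant at $\lambda=0$ is $4\alpha^4/(1+\xi^2)\neq0$. Thus $b=O(\lambda^4)$ and $a=O(\lambda^3)$.
\end{proof}

\subsection{The generic condition}
To leading order, the mass of the soliton is $2\alpha^2\lambda$, while $\lambda_s=b_4(\xi)\lambda^5$ and $\xi_s=a_3(\xi)\lambda^4$. Accordingly, we define $\cF_A$ as the set of $c\in\cF$ for which there is a compact interval $J$ so that
\begin{equation}\label{def-FA}
a_3\neq0\ \text{ in }J,\qquad\Big|\int_J\Big(\frac{b_4}{a_3}+\frac{2\alpha'}\alpha\Big)d\xi\Big|>2\log A .
\end{equation}

\begin{lemma}
The set $\cF_A$ is open and dense in $\cF$.
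\end{lemma}

\begin{proof}
Openness follows from Lemma~\ref{l:app}. For density, note that \eqref{order-j} gives $b_j=-\la F_j,Q\ra$ and $a_j=\la F_j,iQ'\ra$. Suppose that we add $itg$ to $c$, where $g$ is a real function of $\xi_1-\xi_2$ and $\xi_2-\xi_3$ which vanishes to order $j$ at the origin. The terms of order less than $j$ are unchanged. The source $F_j$ changes by $-t\alpha^2G^0(Q)$, where the symbol of $G^0$ is the leading Taylor polynomial of $g$.

We compute the pairings in the coordinates $(\xi_{avg},p,q)$ from the proof of Lemma~\ref{l:mass}, so that $\xi_4=\xi_{avg}+\frac12(p-q)$. The positive density $\prod_{i=1}^4\hat Q(\xi_i)$ is even in each of these coordinates.

First we take $g=pq(p-q)e^{-p^2-q^2}$, which preserves $\cF$. Then $a_3$ changes by a nonzero multiple of
\[
t\alpha^2\int pq(p-q)\,\xi_4\prod\hat Q(\xi_i)=-t\alpha^2\int p^2q^2\prod\hat Q(\xi_i).
\]
So after an arbitrarily small perturbation we may assume that $a_3$ is not identically zero.

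Next we take $g=g_4$ from \eqref{def-g}. This leaves $a_3$ and $\alpha$ unchanged, and changes $b_4$ by a nonzero multiple of $t\alpha^2$. Let $J_0$ be a component of $\{a_3\ne0\}$. Since $a_3$ is bounded and Lipschitz and $\alpha\approx1$, we have $\int_{J_0}\alpha^2|a_3|^{-1}=\infty$. Hence the integrals in \eqref{def-FA} are unbounded as $J$ ranges over the compact subintervals of $J_0$, except for at most one value of $t$.
\end{proof}

\subsection{A linear estimate}
Let $h\ll1$. On a time interval of length $O(h^{-4})$ with one endpoint at $0$, we consider the equation
\begin{equation}\label{lin}
z_s=\mathcal Az-a\cK z+\cB z+f,\qquad\mathcal A=-iL_0-b(\Lambda-\tfrac12)-i\omega-iay-\beta\partial .
\end{equation}
We assume that the coefficients are real functions of $s$, that $a$ has constant sign, and that
\begin{equation}\label{coef}
|a|\approx h^3,\qquad|b|\lesssim h^4,\qquad|\beta|\lesssim h .
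\end{equation}
The real-linear operators $\cB(s)$ are assumed to satisfy
\begin{equation}\label{B-hyp}
\|\cB\|_{H^{\frac38,-4}\to H^{-\frac38,4}}\lesssim h^{\frac34},\qquad|\la\cB e_1,e_2\ra|\lesssim h^2\quad\text{for the constants }e_1,e_2\in\{1,i\}.
\end{equation}

\begin{proposition}\label{p:lin}
Schwartz solutions to \eqref{lin} satisfy
\[
\|z\|_{L^\infty L^2}\lesssim\|z(0)\|_{L^2}+\|f\|_{L^1L^2}.
\]
\end{proposition}

\begin{proof}
Fix a dyadic $\rho_0\approx h$ with $\rho_0\ge4|\beta|$. We use a Littlewood--Paley decomposition $1=\sum P_\rho$ with real symbols. The symbol of $P_{\rho_0}$ is supported in $[-2\rho_0,2\rho_0]$. For each dyadic $\rho>\rho_0$ there are two pieces, supported in $\pm[\rho/2,2\rho]$. With $r=\min(\rho,1)$ we set
\[
X=\|z\|_{L^\infty L^2},\qquad\bN(z)=\sup_\rho\,(r\rho)^{\frac12}\|w(ry)P_\rho z\|_{L^2_{s,y}} .
\]

\step{1} The localized terms. For $\rho\le1$, writing $P_\rho z$ as its convolution with a Schwartz function on the scale $\rho^{-1}$ gives
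\[
|P_\rho z(y)|+\rho^{-1}|\partial P_\rho z(y)|\lesssim\la y\ra^2\rho^{\frac12}\|w(\rho\,\cdot)P_\rho z\|_{L^2}.
\]
Thus $P_\rho z(s,0)$ is $O(\rho^{-1/2}\bN)$ in $L^2_s$, and $P_\rho z-P_\rho z(s,0)$ is $O(\rho^{1/2}\bN)$ in $L^2H^{1,-4}$. For $\rho>1$, the function $P_\rho z$ is $O(\rho^{-1/8}\bN)$ in $L^2H^{3/8,-4}$. Summing, we obtain
\begin{equation}\label{split}
z=z_0(s)+z_1(s,y),\qquad\|z_0\|_{L^2}\lesssim h^{-\frac12}\bN(z),\quad\|z_1\|_{L^2H^{\frac38,-4}}\lesssim\bN(z).
\end{equation}
This applies to any function, so \eqref{B-hyp} yields
\begin{equation}\label{B-bi}
\int|\la\cB z,z'\ra|\,ds\lesssim h^{\frac14}\bN(z)\bN(z').
\end{equation}

\step{2} The multipliers. Let $\phi$ be bounded with $\phi'=w^2$. We use the self-adjoint operators
\[
Z=1,\qquad Z=\arctan(D/\rho),\qquad Z=P_\rho\,\phi(ry)P_\rho .
\]
They are uniformly bounded on $L^2$ and $H^{-1}$, and $[Z,\Lambda]$ is uniformly bounded on $L^2$. We also have $\bN(Zz)\lesssim\bN(z)$, because on each Littlewood--Paley piece the Fourier multipliers involved are convolutions with Schwartz functions on the dual scale. Since $\mathcal A$ is skew-adjoint,
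\begin{equation}\label{Z-id}
\frac d{ds}\la Zz,z\ra=\la[Z,\mathcal A]z,z\ra-2a\la\cK z,Zz\ra+2\la\cB z+f,Zz\ra .
\end{equation}
By \eqref{B-bi}, the time integral of the last term is $O(\mathbf R)$, where
\[
\mathbf R=h^{\frac14}\bN(z)^2+X\|f\|_{L^1L^2}.
\]
The commutator with $b\Lambda$ contributes $O(X^2)$, and vanishes for $Z=1$.

For $Z=1$ and $Z=\arctan D$ we have $\la\cK z,Zz\ra=\la i[ZL_0^{-1},\tau]z,z\ra$. The kernel of this commutator decays rapidly in both variables. So by \eqref{split} the term containing $\cK$ contributes $O(h^2\bN(z)^2)$. For $Z=1$ we conclude that
\begin{equation}\label{lin-X}
X^2\lesssim\|z(0)\|_{L^2}^2+\mathbf R .
\end{equation}

For $Z=\arctan(D/\rho)$ we have $[Z,-iay]=-a\rho^{-1}\la D/\rho\ra^{-2}$, which has a definite sign. Hence \eqref{Z-id} gives
\begin{equation}\label{sweep}
h^3\rho^{-1}\|\la D/\rho\ra^{-1}z\|_{L^2_{s,y}}^2\lesssim X^2+\mathbf R,
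\end{equation}
at first for $\rho=1$. As $|\la\cK z,Zz\ra|\lesssim\|z\|_{H^{-1}}^2$, it follows that the term containing $\cK$ contributes $O(X^2+\mathbf R)$ for all our multipliers. So \eqref{sweep} holds for all $\rho\ge\rho_0$. For $\rho=\rho_0$ it controls the lowest frequency piece in $\bN(z)$.

Finally, let $Z=P_\rho\phi(ry)P_\rho$ with $\rho>\rho_0$, and put $g=w(ry)P_\rho z$. Then
\[
\la[Z,-iL_0-\beta\partial]z,z\ra=r\la(2D+\beta)g,g\ra .
\]
The spectrum of $g$ lies in $\pm[3\rho/8,\infty)$, so this has a definite sign and absolute value at least $\frac12r\rho\|g\|_{L^2}^2$. Moreover $|\la i[Z,y]z,z\ra|\lesssim\rho^{-1}\|\la D/\rho\ra^{-1}z\|_{L^2}^2$, so the commutator with $iay$ is controlled by \eqref{sweep}. Altogether,
\[
\bN(z)^2\lesssim X^2+\mathbf R .
\]
For small $h$, this and \eqref{lin-X} imply the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{t:generic}}
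Let $c\in\cF_A$, with $J$ as in \eqref{def-FA}. We start $\xi$ at the endpoint of $J$ from which the oriented integral in \eqref{def-FA} is positive. We choose the time direction in which $\xi_s=a_3\lambda^4$ points into $J$. The data is given by \eqref{ansatz} with $\lambda=h$ and $U=U_{h,\xi}$, where $h\approx\epsilon^2$ is chosen so that $\|u_0\|_{L^2}=\epsilon$.

As in Section~\ref{s:mod} we write $U=U_{\lambda,\xi}+v$ with $v\perp i\cN$, and set $p=p_{\lambda,\xi}+q$. For a large constant $K=K(c,J)$ we make the bootstrap assumptions
\begin{equation}\label{boot2}
\xi\in J,\qquad K^{-1}h\le\lambda\le Kh,\qquad\|v\|_{H^1}\le h^{10}.
\end{equation}
By \eqref{U-eq}, \eqref{app} and \eqref{tri},
\begin{equation}\label{v-eq2}
v_s=\cH v+\cV v-\Gamma_pv-\tilde\Gamma_qU_{\lambda,\xi}+O_{H^1}(h^{20}),
\end{equation}
where
\[
\cV=-i\big[C_{\lambda,\xi}'(U_{\lambda,\xi})-C_{0,\xi}'(Q)\big].
\]

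\step{1} Bounds for $\cV$. For $0\le\gamma\le1$, the symbol of $C_{\lambda,\xi}-C_{0,\xi}$ and all its derivatives are $O(h^\gamma\la\zeta\ra^\gamma)$. After subtracting the linear Taylor term they are $O(h^2\la\zeta\ra^2)$. Freezing two entries of a trilinear form at Schwartz functions yields a pseudodifferential operator in $v$ or $\bar v$ whose symbol is Schwartz in $y$. A Fourier expansion of this symbol in $y$ reduces its mapping properties to those of Fourier multipliers. Consequently, for all $\sigma,j,j'$,
\begin{equation}\label{V-bd}
\|\cV\|_{H^{\sigma,j}\to H^{\sigma-\gamma,j'}}\lesssim h^\gamma,\qquad\|\cV-\lambda\cV_1\|_{H^{\sigma,j}\to H^{\sigma-2,j'}}\lesssim h^2 .
\end{equation}
Here the differential operator $\cV_1$ comes from $U_1$ and from the linear Taylor term, so it reverses parity. By the Leibniz rule, $[\partial,\cV]$ is bounded on $L^2$.

\step{2} The modulation equations. We have $\tilde\Gamma_qU_{\lambda,\xi}=\Gamma_q^0Q+O_\cS(h|q|)$. Pairing \eqref{v-eq2} with $i\cN$ gives first $|q|\lesssim h^{11}$, and then
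\[
q=q_1(v)+O(h^{20}),
\]
where $q_1(v)$ consists of pairings of $v$ with functions of size $O(h)$ in $\cS$. By Lemma~\ref{l:app}, the bounds \eqref{coef} hold, $\omega=O(h^2)$, and
\begin{equation}\label{ode}
\xi_s=a_3(\xi)\lambda^4+O(h^5),\qquad\frac{d\log\lambda}{d\xi}=\frac{b_4}{a_3}+O(h).
\end{equation}
This improves the bound for $\lambda$ in \eqref{boot2}, if $K$ is large and then $h$ is small. It also shows that $|s|\lesssim h^{-4}$ for as long as \eqref{boot2} holds.

\step{3} The bound for $v$. By Lemma~\ref{l:T}, $z=Tv$ solves \eqref{lin} with $z(0)=0$ and
\[
\cB z=T\cV Rz-[T,i\omega+\beta\partial]Rz-a\big([T,iy]R-\cK\big)z-T\tilde\Gamma_{q_1(Rz)}U_{\lambda,\xi},
\]
\[
f=-b\big([T,\Lambda]R+\tfrac12\big)z-a\lambda\frac{\alpha'}\alpha z+O_{H^1}(h^{20}).
\]
Since $T\Gamma_q^0Q=0$, the last term in $\cB$ is a smoothing localized operator of size $O(h^2)$. The first bound in \eqref{B-hyp} then follows from \eqref{comm} and \eqref{V-bd} with $\gamma=\frac34$. For the second, note that up to $O(h^2)$ the operator $\cB$ equals $\lambda T\cV_1R-\beta[T,\partial]R$. This reverses parity, while constants are even.

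Proposition~\ref{p:lin} gives
\[
\|z(s)\|_{L^2}\lesssim\Big|\int_0^s\big(h^4\|z\|_{L^2}+h^{20}\big)ds'\Big|,
\]
so $\|z\|_{L^2}\lesssim h^{16}$ by Gronwall's inequality. Next, $[\partial,\cB]$ and $[\partial,\cK]$ are bounded on $L^2$, and $[\partial,\mathcal A]=-b\partial-ia$. Hence $z_y$ solves \eqref{lin} with a source of size $O(h^4\|z_y\|_{L^2}+h^{16})$ in $L^2$. A second application of the proposition gives $\|z_y\|_{L^2}\lesssim h^{12}$. Thus $v=Rz$ is $O(h^{12})$ in $H^1$, which improves \eqref{boot2}.

\step{4} Conclusion. The solution can now be continued until $\xi$ reaches the other endpoint of $J$. This happens at a time $|t|\lesssim h^{-6}\approx\epsilon^{-12}$. Throughout we have $\|u\|_{L^2}^2=2\alpha(\xi)^2\lambda\,(1+O(h))$. So by \eqref{ode} and \eqref{def-FA}, at the final time $\|u(t)\|_{L^2}^2\ge A^2\epsilon^2$, provided that $\epsilon$ is small enough. \qed

\begin{thebibliography}{99}

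\bibitem{CGNT}
S.-M. Chang, S.~Gustafson, K.~Nakanishi, and T.-P. Tsai.
Spectra of linearized operators for NLS solitary waves.
\emph{SIAM J. Math. Anal.}, 39(4):1070--1111, 2007/08.

\bibitem{I-method}
J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, and T.~Tao.
Almost conservation laws and global rough solutions to a nonlinear Schr\"odinger equation.
\emph{Math. Res. Lett.}, 9(5-6):659--682, 2002.

\bibitem{CKSTT}
J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, and T.~Tao.
Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\mathbb R^3$.
\emph{Comm. Pure Appl. Math.}, 57(8):987--1014, 2004.

\bibitem{Dodson}
B.~Dodson.
Global well-posedness and scattering for the defocusing, $L^2$ critical, nonlinear Schr\"odinger equation when $d=1$.
\emph{Amer. J. Math.}, 138(2):531--569, 2016.

\bibitem{Glimm}
J.~Glimm.
Solutions in the large for nonlinear hyperbolic systems of equations.
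\emph{Comm. Pure Appl. Math.}, 18:697--715, 1965.

\bibitem{HN}
N.~Hayashi and P.~I. Naumkin.
Asymptotics for large time of solutions to the nonlinear Schr\"odinger and Hartree equations.
\emph{Amer. J. Math.}, 120(2):369--389, 1998.

\bibitem{IMT}
M.~Ifrim, R.~Martinez, and D.~Tataru.
Global solutions for 1D cubic defocusing dispersive equations, Part V: low regularity NLS.
arXiv:2608.17156.

\bibitem{IT-NLS}
M.~Ifrim and D.~Tataru.
Global bounds for the cubic nonlinear Schr\"odinger equation (NLS) in one space dimension.
\emph{Nonlinearity}, 28(8):2661--2675, 2015.

\bibitem{IT1}
M.~Ifrim and D.~Tataru.
Global solutions for 1D cubic defocusing dispersive equations: Part I.
arXiv:2205.12212.

\bibitem{IT2}
M.~Ifrim and D.~Tataru.
Long time solutions for 1D cubic dispersive equations, Part II: the focusing case.
arXiv:2210.17007.

\bibitem{IT3}
M.~Ifrim and D.~Tataru.
Global solutions for 1D cubic dispersive equations, Part III: the quasilinear Schr\"odinger flow.
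arXiv:2306.00570.

\bibitem{IT4}
M.~Ifrim and D.~Tataru.
Global solutions for 1D cubic defocusing dispersive equations, Part IV: general dispersion relations.
arXiv:2410.10052.

\bibitem{IT-survey}
M.~Ifrim and D.~Tataru.
The global well-posedness conjecture for 1D cubic dispersive equations.
arXiv:2311.15076.

\bibitem{KN}
D.~J. Kaup and A.~C. Newell.
Solitons as particles, oscillators, and in slowly changing media: a singular perturbation theory.
\emph{Proc. Roy. Soc. London Ser. A}, 361:413--446, 1978.

\bibitem{KMM}
M.~Kowalczyk, Y.~Martel, and C.~Mu\~noz.
Kink dynamics in the $\phi^4$ model: asymptotic stability for odd perturbations in the energy space.
\emph{J. Amer. Math. Soc.}, 30(3):769--798, 2017.

\bibitem{Martel}
Y.~Martel.
Asymptotic stability of solitary waves for the 1D cubic-quintic Schr\"odinger equation with no internal mode.
\emph{Probab. Math. Phys.}, 3(4):839--867, 2022.

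\bibitem{PV}
F.~Planchon and L.~Vega.
Bilinear virial identities and applications.
\emph{Ann. Sci. \'Ec. Norm. Sup\'er. (4)}, 42(2):261--290, 2009.

\bibitem{Rialland}
G.~Rialland.
Asymptotic stability of solitary waves for the 1D near-cubic non-linear Schr\"odinger equation in the absence of internal modes.
arXiv:2310.01019.

\bibitem{Weinstein}
M.~I. Weinstein.
Modulational stability of ground states of nonlinear Schr\"odinger equations.
\emph{SIAM J. Math. Anal.}, 16(3):472--491, 1985.

\end{thebibliography}

\end{document}
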